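\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\hat S}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\err}{\operatorname{err}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{The Speed of Learning on Bayesian Social Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
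\maketitle

\begin{abstract}
Bayesian agents on a social network each receive one private signal about a
binary state, and then repeatedly observe their neighbors' actions. Mossel,
Sly and Tamuz proved, by a compactness argument that gives no rate, that on
large undirected networks the agents learn the state, provided that they have
identical preferences and non-atomic private beliefs.

We show that arbitrarily small payoff shocks make learning fast and robust. On
every infinite connected undirected graph, the probability of a mistake at time
$t$ is at most $C\exp(-c\log^2 t/\log\log t)$, with constants that do not depend
on the graph. Signals may be bounded, atomic and differently distributed, and
preferences may differ. We also give an explicit bound for all finite graphs.
The shocks cannot be omitted: without them learning can be arbitrarily slow,
and an arbitrarily small switching cost can prevent it altogether.
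\end{abstract}

\section{Introduction}

We consider agents who occupy the vertices of a connected undirected graph and
are uncertain about a state of the world $S\in\{0,1\}$. Each receives a single
private signal. In each period she takes a binary action, sees the actions of
her neighbors, and updates her belief by Bayes' rule. The model is due to Gale
and Kariv~\cite{GK}. Mossel, Sly and Tamuz~\cite{MST} proved that if all agents
always play their best guess of $S$, and if private beliefs are identically
distributed and non-atomic, then on a large graph the agents are likely to end up
with the correct action.

Two questions are left open by this theorem. The first is how long learning
takes, and how large the society must be. The proof passes to limits of graphs
and bounds neither quantity. The second is whether learning survives small
changes in behavior. The proof rests on the imitation principle, by which an
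agent does at least as well as the neighbor she could have copied. This
principle is lost as soon as two neighbors have slightly different payoffs.

We answer both questions for agents who are \emph{responsive}: when an agent is
nearly indifferent, the probability that she takes action $1$ increases with her
belief at a positive rate. This is how a myopic agent behaves when her payoffs
are subject to small independent shocks. The range of beliefs in which she is
responsive may be arbitrarily narrow. Outside of it she may simply play her best
guess, so that a confident agent reveals nothing about the strength of her
evidence.

Our main result (Theorem~\ref{thm:time}) is that responsive agents learn faster
than any power of time, uniformly over all infinite connected graphs. In
particular, the expected number of mistakes that an agent ever makes is bounded
by a constant that does not depend on the network. The signals need only be
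informative. Theorem~\ref{thm:finite} is a corresponding bound in terms of the
number of agents.

We then show that the unperturbed model is a borderline case. There, learning can
be arbitrarily slow (Theorem~\ref{thm:slow}). If changing one's action carries a
small random cost, then learning is fast on every graph when the cost can take
either sign, and fails on the infinite chain, even with Gaussian signals, when
the cost is bounded below by a positive number (Theorem~\ref{thm:cost}).

The proof of Theorem~\ref{thm:time} uses neither compactness nor imitation. We
first show that, outside an event of probability $e^{-L}$, two neighbors favor
different states in only polynomially many (in $L$) of the first $e^L$ periods.
The difficulty is to exclude long spells of near indifference. Responsiveness
makes such a spell spread to many agents, and many agents cannot be indifferent
together. It follows that a lasting mistake must be shared by a large region.
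Most agents in this region held the correct opinion at an earlier time, and so
an agent whose early and late opinions coincide has much better evidence than
either opinion provides alone. Finally, when many independent agents have such
evidence, a shared mistake is about as unlikely as this evidence is misleading.
Iterating the last two steps gives the rate.

\subsection{Related literature}

\subsubsection{Agreement}
The study of agreement among Bayesian agents begins with Aumann~\cite{Aumann} and
Geanakoplos and Polemarchakis~\cite{GP}. On networks, Gale and Kariv~\cite{GK} and
Rosenberg, Solan and Vieille~\cite{RSV} show that neighbors can disagree in the
limit only when they are indifferent. Aaronson~\cite{Aaronson} bounds the time to
agreement using the quadratic variation of beliefs, and we use this idea in
Lemma~\ref{lem:beliefs}.

Mossel, Mueller-Frank, Sly and Tamuz~\cite{SLE} show that an infinite group cannot
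be commonly indifferent, since any event is almost independent of most private
signals. The last step of Lemma~\ref{lem:indiff} is a quantitative form of their
argument.

\subsubsection{Agents on social networks}
The closest work is~\cite{MST}, which is extended to forward looking agents
in~\cite{MST15}. The idea of collecting almost independent estimates from distant
regions comes from there, and Lemma~\ref{lem:base} is a version of it. Bounds on
the limiting error are given in~\cite{MST11} for agents who agree on their beliefs
or have unbounded signals. Kanoria and Tamuz~\cite{KT} study the speed of
convergence on trees. Our appendix uses their factorization of the process, which
builds on~\cite{KM}. We are not aware of an earlier bound on the time that
Bayesian agents with a single signal and binary actions need to learn on a general
graph.

Speed is better understood when agents receive a new signal in every
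period~\cite{HMST,HST,Rospuskova}. In that setting even an isolated agent learns
exponentially fast. In ours, all progress has to come from increasingly distant
agents.

\subsubsection{Herd behavior}
When agents act once and in sequence, bounded signals can lead to incorrect
herds~\cite{Banerjee,BHW,SS}. Private preferences with full support remove
herding~\cite{GPR}, while on sparse networks differences in preferences can
obstruct learning~\cite{LS}. Our shocks may have arbitrarily small support.
Rosenberg and Vieille~\cite{RV} call learning efficient when the expected number
of mistakes is finite. Theorem~\ref{thm:time} gives this property to each agent of
every infinite network.

\section{Formal definitions, results and examples}

\subsection{Main definitions}

\begin{definition}
The \textbf{social network} $G=(V,E)$ is a connected, undirected, locally finite
graph. The \textbf{state} $S$ is uniform on $\{0,1\}$. Each agent $u\in V$ has a
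\textbf{private signal} $W_u$. The signals are independent given $S$, but need not
be identically distributed. We write $\P_s$ and $\E_s$ for probability and
expectation given $S=s$.
\end{definition}

\begin{definition}
In period $t\in\{1,2,\dots\}$ agent $u$ takes an \textbf{action}
$A_u(t)\in\{0,1\}$. Her past actions are $\bar A_u(t)=(A_u(1),\dots,A_u(t-1))$. Her
information $\cF_u(t)$ is generated by $W_u$ and by the past actions of $u$ and her
neighbors. Her \textbf{belief} is $X_u(t)=\P[S=1\mid\cF_u(t)]$. She acts according
to a measurable \textbf{rule} $\phi_{u,t}$ with values in $[0,1]$:
\[
  A_u(t)=\one\bigl\{U_u(t)\le\phi_{u,t}(X_u(t),\bar A_u(t))\bigr\},
\]
where the $U_u(t)$ are uniform on $[0,1]$, and independent of each other, of the
state and of the signals.
\end{definition}

Beliefs are computed under the true law of the process, so the graph, the signal
distributions and the rules are known to all. The \emph{unperturbed model}
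of~\cite{MST} is the case in which $A_u(t)=1$ when $X_u(t)>\half$ and $A_u(t)=0$
when $X_u(t)<\half$.

\begin{definition}\label{def:resp}
Let $0<\alpha\le\half$ and $\beta>0$. The agents are
\textbf{$(\alpha,\beta)$-responsive} if the following hold for every $u$.
\begin{enumerate}
\item The first action is informative: $\P_1[A_u(1)=1]-\P_0[A_u(1)=1]\ge\beta$.
\item For every $t\ge2$ and every history $\bar a$, the function
$\phi=\phi_{u,t}(\cdot,\bar a)$ is non-decreasing, and
\[
  \phi(y)-\phi(x)\ge\alpha(y-x)\qquad\text{for }\half-\alpha\le x\le y\le\half+\alpha .
\]
\end{enumerate}
They are \textbf{decisive} if these functions also satisfy
$|\phi(x)-s|\le|x-s|/\alpha$ for $s\in\{0,1\}$ and all $x$.
\end{definition}

\begin{definition}
The \textbf{opinion} of $u$ at time $t$ is $\op_u(t)=\one\{X_u(t)>\half\}$, and her
\textbf{error} is
\[
 \err_u(t)=\P[\op_u(t)\ne S]=\E[\min\{X_u(t),1-X_u(t)\}].
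\]
\end{definition}

For decisive agents and $t\ge2$, the error controls the probability of a wrong
action:
\begin{equation}\label{eq:action}
 \P[A_u(t)\ne S]\le\tfrac1\alpha\,\E|X_u(t)-S|
 =\tfrac2\alpha\,\E[X_u(t)(1-X_u(t))]\le\tfrac2\alpha\err_u(t).
\end{equation}

In the following examples agents are myopic and receive payoff $1$ for matching
the state. The two conditional distributions of each signal are at total variation
distance at least $d>0$.

\begin{example}[Payoff shocks]
Fix $0<\sigma<\half$. Action $1$ gives agent $u$ an additional payoff
$b_u+\zeta_u(t)$. The bias $b_u\in[-\sigma/2,\sigma/2]$ is known, and the private
shocks $\zeta_u(t)$ are i.i.d.\ and uniform on $[-\sigma,\sigma]$. Then $\phi(x)$ is
the truncation of $\half+(2x-1+b_u)/(2\sigma)$ to $[0,1]$. The agents are responsive
and decisive, with $\alpha=\sigma/4$ and $\beta=2\alpha^2d^2$. Indeed, for
$X=X_u(1)$, the difference in the first condition equals
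\[
 4\,\E\bigl[(X-\half)(\phi(X)-\phi(\half))\bigr]\ge8\alpha^2\,\E\bigl[(X-\half)^2\bigr]\ge2\alpha^2d^2 .
\]
\end{example}

\begin{example}[Switching costs]\label{ex:cost}
Fix $-1<a\le b<1$. In the first period each agent plays her best guess. In each
later period she privately draws an independent cost, uniform on $[a,b]$, which she
pays if she changes her action. If $a<0<b$, then the agents are responsive and
decisive, with $\beta=d$ and $\alpha=\half\min\{|a|,b,1-|a|,1-b\}$. The case $a=b=0$
is the unperturbed model.
\end{example}

\subsection{Main results}

Our first theorem bounds the time needed to learn.

\begin{maintheorem}\label{thm:time}
For all $\alpha,\beta$ there are $C,c>0$ such that for $(\alpha,\beta)$-responsive
agents on any connected undirected graph $G$, for every agent $u$ and every
$3\le t\le\diam G$,
\[
  \err_u(t)\le C\exp\Bigl(-c\,\frac{(\log t)^2}{\log\log t}\Bigr).
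\]
\end{maintheorem}

If $G$ is infinite, then the bound holds for all $t\ge3$. If the agents are also
decisive, then by \eqref{eq:action} each of them takes the correct action from some
time on, and every moment of this time is bounded in terms of $\alpha$ and $\beta$
alone.

Beliefs are bounded martingales, and so the limits $X_u=\lim_tX_u(t)$ exist. Our
second theorem is asymptotic learning with an explicit rate.

\begin{maintheorem}\label{thm:finite}
For all $\alpha,\beta$ there are $C,c>0$ such that for $(\alpha,\beta)$-responsive
agents on any connected undirected graph with $n\ge3$ vertices, the limiting opinion
$\op=\one\{X_u>\half\}$ is almost surely the same for all $u$, and
\[
  \P[\op\ne S]\le C\exp\bigl(-\exp\bigl(c\sqrt{\log\log n}\,\bigr)\bigr).
\]
\end{maintheorem}

Since $\lim_t\err_u(t)=\P[\op\neq S]$, the limiting error is also subject to
Theorem~\ref{thm:time} with $t=\diam G$. On grids of a fixed dimension, for example,
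it is smaller than any power of $1/n$.

\begin{remark}
The proofs use only that $A_u(t)$ lies in $[0,1]$ and is randomized independently
with mean $\phi_{u,t}$, the first condition being read as a difference of means.
Both theorems therefore also apply to agents who announce their beliefs, or their
beliefs truncated to any fixed interval around $\half$.
\end{remark}

\subsection{Note on responsive vs.\ unresponsive agents}

The next two theorems concern identically distributed signals whose conditional
laws $\mu_0,\mu_1$ are mutually absolutely continuous. Let
$z=\log\frac{d\mu_1}{d\mu_0}$. We call the signals \textbf{regular} if $z$ is
non-atomic and unbounded, and if the law of $z$ under $\mu_1$ is the law of $-z$ under
$\mu_0$. Gaussian signals are regular. In the unperturbed model, agents with regular
signals learn $S$ on the infinite chain $\Z$~\cite{MST}.

\begin{maintheorem}\label{thm:cost}
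Consider the switching costs of Example~\ref{ex:cost}.
\begin{enumerate}
\item If $a<0<b$, then on every infinite connected graph each agent almost surely
takes the correct action from some time on.
\item For any regular signals there is a $b_0>0$ such that if $0<a\le b\le b_0$, then on
$\Z$ each agent, with positive probability, takes the wrong action in every period.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{thm:slow}
For every sequence $\eps_t\to0$ there are regular signals such that, in the unperturbed
model on $\Z$, $\P[A_u(t)\ne S]\ge\eps_t$ for all large $t$.
\end{maintheorem}

Thus non-atomicity alone yields no bound of the kind given in Theorem~\ref{thm:time}.
In both theorems a small block of mistaken agents is protected by a deadlock at each of
its ends.

Some questions remain. We do not know whether the rates in Theorems~\ref{thm:time}
and~\ref{thm:finite} are optimal. We do not obtain an explicit rate in $n$ for the
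unperturbed model. Finally, the two negative results use the symmetry of the chain and
of the signals. They hold on a cycle of $n$ agents up to time $n/3$, but we make no claim
about the limit on a finite cycle.

\section{Proofs}

Subsections~\ref{sec:beliefs} and~\ref{sec:opinions} bound the number of disagreements
between neighbors. Subsections~\ref{sec:base} and~\ref{sec:amp} turn this bound into
accuracy. We prove Theorem~\ref{thm:time} in Subsection~\ref{sec:time} and
Theorem~\ref{thm:finite} in Subsection~\ref{sec:finite}. The first part of
Theorem~\ref{thm:cost} follows from Theorem~\ref{thm:time}, \eqref{eq:action} and the
Borel--Cantelli lemma. The negative results are proved in Appendix~\ref{app}.

\subsection{Additional general notation}

Throughout this section the agents are $(\alpha,\beta)$-responsive, and constants depend
only on $\alpha$ and $\beta$. The letter $L$ denotes an integer that is larger than such
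a constant, and
\[
 \Lambda=L^{25}.
\]
We write $d(u,v)$ for graph distance and $B_r(u)$ for the ball of radius $r$ around $u$.
Three elementary facts will be used repeatedly.
\begin{itemize}
\item The opinion $\op_u(t)$ is a best estimator of $S$ given $\cF_u(t)$. Hence $\err_u(t)$
is non-increasing in $t$, and
\begin{equation}\label{eq:gap}
 \P_1[\op_u(t)=1]-\P_0[\op_u(t)=1]=1-2\err_u(t)\ge\beta .
\end{equation}
\item By induction on $t$, the information $\cF_u(t)$ is determined by the variables $W_v$
and $U_v(\cdot)$ with $v\in B_t(u)$. Hence if the balls $B_{t_i}(u_i)$ are disjoint, then
the $\cF_{u_i}(t_i)$ are independent given $S$.
\item If $\diam G\ge2r$, then every vertex is the start of a geodesic of length $r$.
\end{itemize}
We also need the following standard form of Khas'minskii's lemma.

\begin{lemma}\label{lem:count}
Let $\xi_1,\dots,\xi_J\in\{0,1\}$ be adapted to a filtration $(\cG_j)$, and let $M\ge1$.
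If $\E[\sum_{i>j}\xi_i\mid\cG_j]\le M$ for all $j\ge0$, then
$\P[\sum_j\xi_j\ge3Mk]\le2^{-k}$ for every integer $k\ge1$.
\end{lemma}
\begin{proof}
By Markov's inequality, after any stopping time the conditional probability of
$\lceil2M\rceil\le3M$ further ones is at most $\half$. Apply this $k$ times.
\end{proof}

\subsection{Agreement of beliefs}\label{sec:beliefs}

Let $Y_u(t)$ be the truncation of $X_u(t)$ to $[\half-\alpha,\half+\alpha]$, and let
$\delta=L^{-3}$.

\begin{lemma}\label{lem:beliefs}
Let $u$ and $v$ be neighbors. With probability at least $1-e^{-10L}$, there are at most
$L^{21}$ periods $t\le e^L$ in which $|Y_u(t)-Y_v(t)|>3\delta$.
\end{lemma}
\begin{proof}
If $Y_u(t)-Y_v(t)>3\delta$, then there is a $\theta\in\delta\Z$ with
$[\theta-\delta,\theta+\delta]\subseteq[\half-\alpha,\half+\alpha]$ and
\begin{equation}\label{eq:split}
 X_u(t)\ge\theta+\delta,\qquad X_v(t)\le\theta-\delta .
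\end{equation}
There are $O(L^3)$ such $\theta$. By symmetry, it suffices to fix one and show that, with
probability at least $1-e^{-12L}$, \eqref{eq:split} holds in only $O(L^{17})$ periods
$t\le e^L$.

Let $m=\lceil1000L/(\alpha\delta)^2\rceil$ and $t_j=2+jm$. Block $j$ consists of the periods
$t_{j-1}\le t<t_j$, and we consider the first $\lfloor e^L\rfloor$ blocks. For
$x\in\{u,v\}$, abbreviate $\phi_{x,t}(\cdot,\bar A_x(t))$ to $\phi_{x,t}(\cdot)$. Say that
block $j$ is
\begin{itemize}
\item \emph{unsteady} for $x$ if $|X_x(t)-X_x(t_{j-1})|>\delta/16$ for some
$t\in[t_{j-1},t_j]$;
\item \emph{noisy} for $x$ if
$\bigl|\sum_t\bigl(A_x(t)-\phi_{x,t}(X_x(t))\bigr)\bigr|\ge m\alpha\delta/8$, where the sum
is over the block.
\end{itemize}
The belief is a martingale whose expected remaining quadratic variation is always at most
$\frac14$. By Doob's inequality, given $\cF_x(t_j)$, the expected number of later blocks that
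are unsteady for $x$ is therefore at most $64\delta^{-2}$. By the Azuma--Hoeffding inequality,
given $\cF_x(t_{j-1})$, block $j$ is noisy for $x$ with probability at most
$2e^{-m\alpha^2\delta^2/32}\le e^{-30L}$. Call a block \emph{good} if it is neither unsteady
nor noisy for either agent.

Let $\xi_j$ be the indicator of the event that, with sums over block $j$,
\[
 \sum_t\bigl(A_u(t)-\phi_{u,t}(\theta+\tfrac\delta2)\bigr)>0
 \quad\text{and}\quad
 \sum_t\bigl(A_v(t)-\phi_{v,t}(\theta-\tfrac\delta2)\bigr)<0 .
\]
It is measurable in the $\sigma$-algebra $\cG_j$ generated by the actions of $u$ and $v$ before
$t_j$. Since the edge is undirected, $\cG_j\subseteq\cF_u(t_j)\cap\cF_v(t_j)$.

In a good block each of the two beliefs varies by at most $\delta/8$. Responsiveness then has two
consequences for such a block.
\begin{enumerate}
\item If \eqref{eq:split} holds in some period of the block, then $\xi_j=1$. Indeed,
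$X_u\ge\theta+7\delta/8$ throughout the block, so the first sum exceeds
$3m\alpha\delta/8-m\alpha\delta/8>0$. The second sum is treated in the same way.
\item If $\xi_j=1$, then $X_u(t_j)-X_v(t_j)>\delta/2$. Indeed, if $X_u(t_j)\le\theta+\delta/4$,
then $X_u\le\theta+3\delta/8$ throughout the block, and the first sum is negative. Likewise
$X_v(t_j)<\theta-\delta/4$.
\end{enumerate}
By the second of these,
\[
 \tfrac\delta2\,\xi_j\le\bigl(X_u(t_j)-X_v(t_j)\bigr)\xi_j+2\cdot\one\{\text{block $j$ is not good}\}.
\]
Both beliefs have conditional expectation $\P[S=1\mid\cG_j]$ given $\cG_j$. Hence
$\xi_j\le\frac4\delta\,\P[\text{block $j$ is not good}\mid\cG_j]$, and so
\[
 \E\Bigl[\sum_{i>j}\xi_i\Bigm|\cG_j\Bigr]\le\tfrac4\delta\,(128\delta^{-2}+1).
\]
Apply Lemma~\ref{lem:count} with $k=20L$ to the $\xi_j$, and to the unsteady blocks of each agent.
With probability at least $1-e^{-12L}$ no block is noisy, and only $O(L\delta^{-3})$ blocks are
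unsteady or have $\xi_j=1$. By the first consequence, these blocks contain every period
$2\le t\le e^L$ in which \eqref{eq:split} holds. Their total length is
$O(mL\delta^{-3})=O(L^{17})$.
\end{proof}

\subsection{Agreement of opinions}\label{sec:opinions}

Neighbors with close beliefs may still have different opinions, if both are nearly indifferent. We
show that this cannot last. Let $\gamma=\min\{\alpha/2,\beta/100\}$.

\begin{lemma}\label{lem:indiff}
Let $|V|\ge L^2$ and $u\in V$. With probability at least $1-e^{-6L}$, there are at most $L^{24}$
periods $t\le e^L$ in which $|X_u(t)-\half|\le\gamma/2$.
\end{lemma}
\begin{proof}
Let $k=\lceil80L/\beta^2\rceil$, $I=\lceil12L/\gamma\rceil$ and $J=2kI$. Since $J=O(L^2)$, we have
$3J\delta\le\gamma/2$ and $JL^{21}\le L^{24}$. For an agent $x$ and $0\le j\le J$, let $E_x^j$ be the
event that
\begin{equation}\label{eq:level}
 |X_x(t)-\half|\le\gamma/2+3j\delta
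\end{equation}
in more than $(J-j)L^{21}$ periods $t\le e^L$. These events increase with $j$. Suppose, for a
contradiction, that $\P[E_u^0]>e^{-6L}$.

Choose a subtree of $G$ with $k$ vertices, one of which is $u$. Let $F$ be the event that the
conclusion of Lemma~\ref{lem:beliefs} fails on some edge of this tree, so that
$\P[F]\le ke^{-10L}$. Since $\gamma<\alpha$, outside $F$ the event $E_x^j$ implies $E_{y}^{j+1}$
whenever $x$ and $y$ are adjacent in the tree and $j<J$.

As $(1+\gamma)^I\ge e^{6L}$, there is an $i<I$ with
$\P[E_u^{2k(i+1)}]\le(1+\gamma)\P[E_u^{2ki}]$. Put $E=E_u^{2ki}$, $p=\P[E]>e^{-6L}$, and
$E_x=E_x^{2ki+k}$ for $x$ in the tree. Outside $F$ we have
$E\subseteq E_x\subseteq E_u^{2k(i+1)}$. Hence
\begin{equation}\label{eq:common}
 \P[E\,\triangle\,E_x]\le\gamma p+ke^{-10L}\le2\gamma p .
\end{equation}

Let $\psi_x=\op_x(1)-\E[\op_x(1)]$ and $R_x=(2S-1)\psi_x$. The event $E_x$ has the form
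$\{\tau\le e^L\}$, where $\tau$ is the stopping time of $x$ at which \eqref{eq:level} has held the
required number of times. On this event $|2X_x(\tau)-1|\le2\gamma$, and so
\[
 \E[R_x\one_{E_x}]=\E\bigl[(2X_x(\tau)-1)\psi_x\one_{E_x}\bigr]\le2\gamma\,\P[E_x].
\]
By \eqref{eq:common}, the average $\bar R$ of the $R_x$ over the tree satisfies
$\E[\bar R\,\one_E]\le5\gamma p\le\beta p/20$.

On the other hand, given $S$, the $R_x$ are independent, lie in subintervals of $[-1,1]$ of length one,
and have means at least $\beta/2$, by \eqref{eq:gap}. Hoeffding's inequality gives
$\P[\bar R<\beta/4]\le e^{-k\beta^2/8}\le e^{-10L}$. Hence
$\E[\bar R\,\one_E]\ge\beta p/4-2e^{-10L}$. The two bounds contradict $p>e^{-6L}$.
\end{proof}

\begin{proposition}\label{prop:agree}
Let $|V|\ge L^2$ and $d(u,x)\le r\le e^L$. With probability at least $1-e^{-4L}$, there are at most
$r\Lambda$ periods $t\le e^L$ in which $\op_u(t)\ne\op_x(t)$.
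\end{proposition}
\begin{proof}
If neighbors $v$ and $w$ have different opinions at time $t$, then $|X_v(t)-\half|\le\gamma/2$ or
$|Y_v(t)-Y_w(t)|\ge\gamma/2>3\delta$. By Lemmas~\ref{lem:beliefs} and~\ref{lem:indiff}, this happens in
at most $\Lambda$ periods $t\le e^L$, except with probability $e^{-5L}$. Take a union bound along a
shortest path from $u$ to $x$.
\end{proof}

\subsection{Almost independent opinions}\label{sec:base}

\begin{definition}
Let $\eps(t)$ be the supremum of $\err_u(t)$ over all $(\alpha,\beta)$-responsive models on graphs of
diameter at least $t$, and over all agents $u$.
\end{definition}

The function $\eps(t)$ is non-increasing. We first show that it vanishes, with no attention to the rate.

\begin{lemma}\label{lem:base}
$\lim_{t\to\infty}\eps(t)=0$.
\end{lemma}
\begin{proof}
Fix $\eta\in(0,1)$ and let $N=\lceil\eta^{-2}\rceil$. We begin with an observation. Given $r$ and $s$, there
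is a $T$ with the following property: if $\diam G\ge T$ and $x_1,\dots,x_N\in B_r(u)$, then in some period
$t\in(s,T]$ all the $x_i$ share the opinion of $u$, except with probability $\eta$ in each state. To see
this, take $T=\lfloor e^L\rfloor$. By Proposition~\ref{prop:agree}, the probability of a disagreement,
averaged over $t\in(s,T]$, is at most $N(r\Lambda/(T-s)+e^{-4L})$. This is less than $\eta/2$ for large $L$.

Call a vector of $m$ opinions of one agent \emph{almost independent} if, in each state, its law is within
total variation distance $3m\eta$ of the product of its marginals. We claim that for every $m$ there is an
$s_m$ such that, if $\diam G\ge s_m$, then every $u$ is within distance $s_m$ of an agent who has $m$ almost
independent opinions by time $s_m$.

This is trivial for $m=1$. Assume it for $m$, and let the diameter be large. Apply it to $N$ points spaced
$5s_m$ apart on a geodesic from $u$. We obtain agents $x_1,\dots,x_N$ within distance $6Ns_m$ of $u$, with
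almost independent vectors $M_1,\dots,M_N$. These vectors are independent of each other given $S$. Choose
$t>s_m$ by the observation. In each state, independence implies that the mutual informations satisfy
\[
 \sum_i I(M_i;\op_u(t))\le I\bigl((M_i)_i;\op_u(t)\bigr)\le\log2 .
\]
Hence for some $i$ the mutual information is at most $2\log2/N$ in both states. By Pinsker's inequality, the
law of $(M_i,\op_u(t))$ is then within $\eta$ of the product of its two marginals. Replacing $\op_u(t)$ by
$\op_{x_i}(t)$ costs a further $2\eta$. Thus $(M_i,\op_{x_i}(t))$ is almost independent, and the claim follows.

An agent $x$ with $m$ almost independent opinions can estimate $S$ by comparing their sum to its
unconditional mean. By \eqref{eq:gap} and Hoeffding's inequality, $\err_x(s_m)\le e^{-m\beta^2/2}+3m\eta$.
One more use of the observation transfers this bound to $u$, at a cost of $\eta$. Now let $\eta\to0$ and then
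$m\to\infty$.
\end{proof}

\subsection{Amplification}\label{sec:amp}

The key to a rate is to let agents abstain.

\begin{definition}
A \textbf{verdict} of agent $x$ at time $t$ is an $\cF_x(t)$-measurable random variable $D\in\{0,1,*\}$ with
$\P[D\ne S]\le\frac14$. Its \textbf{risk} is $\P[D=1-S]$.
\end{definition}

In the next two lemmas $|V|\ge L^2$, and $s$ is a positive integer with $5s\Lambda\le e^L$. We let
$w=4s\Lambda$ and $I=\{s+1,\dots,s+w\}$. By Proposition~\ref{prop:agree}, two agents at distance at most $s$
disagree in at most $w/4$ periods of $I$, except with probability $e^{-4L}$.

The first lemma produces a verdict whose risk is roughly the product of two errors.

\begin{lemma}\label{lem:verdict}
Let $x_1,\dots,x_N\in B_s(u)$ and $t_1,\dots,t_N\le s$ be such that the balls $B_{t_i}(x_i)$ are disjoint.
Suppose that $\err_u(s)\le\eps$ and that $\err_{x_i}(t_i)\le\eps'\le\frac1{12}$ for all $i$. Then some $x_i$
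has a verdict at time $5s\Lambda$ with risk at most
\[
 16\,\eps\,(\eps'+L/N)+2e^{-4L}.
\]
\end{lemma}
\begin{proof}
Let $D_i=\op_{x_i}(t_i)$ if $x_i$ holds this opinion in more than half of the periods of $I$, and let $D_i=*$
otherwise. By Markov's inequality $\P[D_i\ne S]\le\eps'+2\eps'\le\frac14$, so $D_i$ is a verdict.

Let $F$ be the event that the opinion of $u$ is wrong in at least $w/4$ periods of $I$. Then $\P[F]\le4\eps$.
Outside an event of probability $e^{-4L}$, if $D_i=1-S$ then $F$ occurs and $\op_{x_i}(t_i)\ne S$. So if $K$ is
the number of $i$ with $\op_{x_i}(t_i)\ne S$, then
\[
 \frac1N\sum_i\P[D_i=1-S]\le\frac1N\,\E[K\one_F]+e^{-4L}.
\]
Given $S$, the variable $K$ is a sum of $N$ independent indicators with means at most $2\eps'$. Hence
$\E[e^K]\le e^{4N\eps'}$, and $\P[K>4N\eps'+4L]\le e^{-4L}$. It follows that
$\frac1N\E[K\one_F]\le4\eps(4\eps'+4L/N)+e^{-4L}$.
\end{proof}

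The second lemma turns verdicts of low risk back into accurate opinions.

\begin{lemma}\label{lem:opinion}
Let $k=32L$. Suppose that $x_1,\dots,x_k\in B_s(u)$ have verdicts of risk at most $\rho$ at times $t_i\le s$,
and that the balls $B_{t_i}(x_i)$ are disjoint. Then
\[
 \err_u(5s\Lambda)\le4\rho+e^{-3L}.
\]
\end{lemma}
\begin{proof}
Denote the verdicts by $D_i$. Let $H_i$ be the event that $D_i\neq*$ and that $\op_{x_i}(t)=1-D_i$ for some
$t\in I$. At the first such $t$, agent $x_i$ knows $D_i$ and considers $1-D_i$ at least as likely as $D_i$.
Therefore
\begin{equation}\label{eq:overturn}
 \P[H_i,\;D_i=S]\le\P[H_i,\;D_i=1-S]\le\rho .
\end{equation}
Given $S$, the events $\{D_i=S\}$ are independent and have probability at least $\half$. By Hoeffding's
inequality, at least $k/4$ of them occur, except with probability $e^{-k/8}=e^{-4L}$.

Let $F$ be the event that the opinion of $u$ is wrong in at least half of the periods of $I$. Outside an event of
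probability $ke^{-4L}$, if $F$ occurs then every $x_i$ has a wrong opinion in some period of $I$. Hence, outside an
event of probability $(k+1)e^{-4L}\le e^{-3L}$, if $F$ occurs then so do at least $k/4$ of the events
$H_i\cap\{D_i=S\}$. By \eqref{eq:overturn} and Markov's inequality, $\P[F]\le4\rho+e^{-3L}$. Finally, the majority
of $u$'s opinions during $I$ equals $S$ outside $F$, and so $\err_u(5s\Lambda)\le\P[F]$.
\end{proof}

\subsection{The speed of learning}\label{sec:time}

\begin{lemma}\label{lem:rec}
For all large $s$ and all $t\ge s(\log s)^{154}$,
\[
 \eps(t)\le64\,\eps(s)\bigl(\eps(\lfloor\sqrt s\rfloor)+s^{-1/3}\bigr)+e^{-(\log s)^3}.
\]
\end{lemma}
\begin{proof}
Let $\diam G\ge t$. Put $L=\lceil(\log s)^3\rceil$, $q=\lfloor\sqrt s\rfloor$ and $N=\lfloor q/3\rfloor$. For large $s$
we have $L/N\le s^{-1/3}$, and also $\eps(q)\le\frac1{12}$, by Lemma~\ref{lem:base}.

Given any agent $v$, take $N$ points spaced $3q$ apart on a geodesic from $v$, and apply Lemma~\ref{lem:verdict} with
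all $t_i=q$. Some agent in $B_s(v)$ has a verdict at time $s_1=5s\Lambda$ with risk at most
\[
 \rho=16\,\eps(s)\bigl(\eps(q)+s^{-1/3}\bigr)+2e^{-4L}.
\]
Now fix $u$, and do this for $k=32L$ agents $v$ spaced $5s_1$ apart on a geodesic from $u$. The resulting agents are
within distance $s_2=6ks_1$ of $u$, and their balls of radius $s_1$ are disjoint. By Lemma~\ref{lem:opinion},
$\err_u(5s_2\Lambda)\le4\rho+e^{-3L}$.

For large $s$ we have $5s_2\Lambda=4800\,sL^{51}\le s(\log s)^{154}\le\min\{t,e^L\}$. Hence the geodesics exist, both
lemmas apply, and the bound holds at time $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Let
\[
 f(y)=\min\{-\log\eps(\lfloor e^y\rfloor),\,y^2\},\qquad g(y)=\min\{f(y/2),\,y/4\}.
\]
Both functions are non-decreasing, and tend to infinity by Lemma~\ref{lem:base}. For large $y$, Lemma~\ref{lem:rec} with
$s=\lfloor e^y\rfloor$ gives $\eps(\lfloor e^yy^{155}\rfloor)\le129\,e^{-f(y)-g(y)}$. Also
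$(y+155\log y)^2\ge f(y)+g(y)$. Hence, for large $y$,
\[
 f(y+155\log y)\ge f(y)+g(y)-5\ge f(y)+g(y)/2 .
\]
Between $y/2$ and $y$ there is room for $\lfloor y/(310\log y)\rfloor$ such steps. So for some $c>0$ and all large $y$,
\[
 f(y)\ge c\,\frac{y}{\log y}\,\min\{f(y/4),\,y/8\}.
\]
We use this three times. Since $f\ge1$ eventually, $f(y)$ is at least of order $y/\log y$. It is therefore at least of
order $y^2/\log^2y$, and in particular eventually larger than $y$. It is therefore at least of order $y^2/\log y$. Taking
$y=\log t$ proves the theorem for large $t$, and the remaining $t$ are absorbed in $C$.
\end{proof}

\subsection{Finite graphs}\label{sec:finite}

A large graph may have small diameter, and so we need to find disjoint balls without using a single long geodesic. In this
subsection radii are real numbers.

\begin{lemma}\label{lem:geom}
Let $G$ have degrees at most $L^2$. Suppose that $r\le e^{L/2}$ and $\log|B_r(u)|\ge\nu\ge L^{30}$. Then there is a ball
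$B_R(v)$, with $d(u,v)\le2r$ and $R\le r$, that contains at least $e^{2L}$ points $y$, at pairwise distances greater than
$R/4$, each of which satisfies
\[
 \log|B_{R/L^{26}}(y)|\ge\nu/L^{28}.
\]
\end{lemma}
\begin{proof}
Start with $(v,R)=(u,r)$. As long as some $v'\in B_R(v)$ has $|B_{R/2}(v')|\ge e^{-\nu/(2L)}|B_R(v)|$, replace $(v,R)$ by
$(v',R/2)$. During the first $L$ steps the ball keeps at least $e^{\nu/2}$ vertices. Since $r/2^L<1$, the process stops
earlier. Denote the final ball by $B=B_R(v)$. Then $d(u,v)\le2r$ and $|B|\ge e^{\nu/2}$, and the degree bound gives
$R\ge L^{29}$.

Call $y\in B$ \emph{heavy} if $|B_{R/L^{26}}(y)|\ge h=\exp(\nu/L^{28})$. Let $P$ be a maximal set of heavy points at pairwise
distances greater than $R/4$, and let $H=\{v\}\cup\bigcup_{y\in P}B_{R/2}(y)$. Since the process has stopped,
$|H|\le1+|P|e^{-\nu/(2L)}|B|$.

Every vertex of $B$ is reached from $v$, along a geodesic, in at most $2L^{26}$ hops of length at most $R/L^{26}$. A hop that
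starts at a heavy point ends in $H$. So every vertex of $B$ is reached from $H$ in at most $2L^{26}$ hops that start at points
which are not heavy. Each such hop has fewer than $h$ possible endpoints. Therefore
\[
 |B|\le|H|\,h^{3L^{26}}\le\bigl(e^{-\nu/2}+|P|e^{-\nu/(2L)}\bigr)\,e^{3\nu/L^2}\,|B|,
\]
which implies $|P|\ge e^{\nu/(4L)}\ge e^{2L}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $L\to\infty$ in Lemma~\ref{lem:beliefs}. By the Borel--Cantelli lemma, the truncated beliefs of neighbors almost surely
have the same limit. Hence $\op$ does not depend on $u$, and $\P[\op\ne S]\le\err_x(t)$ for all $x$ and $t$. It remains to show
that, for large $L$,
\begin{equation}\label{eq:goal}
 \log n\ge L^{30+112\log L}\quad\Longrightarrow\quad\err_x(t)\le e^{-L}\text{ for some $x$ and $t$}.
\end{equation}
The theorem then follows by taking the largest admissible $L$, which is at least $\exp(c\sqrt{\log\log n})$ for large $n$.

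If some agent has more than $L^2$ neighbors, then by Hoeffding's inequality their first actions bring her error below
$e^{-L^2\beta^2/2}\le e^{-L}$. If $\diam G>e^{L/2}$, then \eqref{eq:goal} follows from Theorem~\ref{thm:time}. So assume that
degrees are at most $L^2$ and that $\diam G\le e^{L/2}$.

Let $\eps_j=2^{-2^j}/200$, so that $\eps_{j+1}=200\eps_j^2$. Let $j^*\le2\log L$ be the first $j$ with $\eps_j\le e^{-L}$. We
define sets of pairs $(x,t)$:
\begin{itemize}
\item $(x,t)\in\cB_{2j}$ if $\err_x(t)\le\eps_j$;
\item $(x,t)\in\cB_{2j+1}$ if $x$ has a verdict at time $t$ with risk at most $33\eps_j^2$.
\end{itemize}
Say that $(x,t)$ is \emph{within $s$} of $v$ if $d(v,x)+t\le s$.

Let $i<2j^*$ and $s\le2e^{L/2}$. Suppose that at least $e^{2L}$ members of $\cB_i$ are within $s$ of $v$, and that their balls
$B_t(x)$ are disjoint. Then some member of $\cB_{i+1}$ is within $11s\Lambda$ of $v$. For even $i$ this is
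Lemma~\ref{lem:verdict}, with $\eps=\eps'=\eps_j$, with one of the members as the center, and with $2\lfloor s\rfloor$ in place
of $s$. For odd $i$ it is Lemma~\ref{lem:opinion}. In both cases the additive terms are absorbed because $\eps_j>e^{-L}$.

We now prove by induction on $i\le2j^*$ that if $r\le e^{L/2}$ and $\log|B_r(u)|\ge L^{30+28i}$, then some member of $\cB_i$ is
within $25\Lambda r$ of $u$. For $i=0$, Lemma~\ref{lem:base} gives a constant $t_0$ with $\eps(t_0)\le\eps_0$. By the degree
bound, both $r$ and $\diam G$ exceed $t_0$, and so $(u,t_0)$ will do.

For the step from $i$ to $i+1$, take $v$, $R$ and the points $y$ from Lemma~\ref{lem:geom}. By the induction hypothesis, there is
a member of $\cB_i$ within $25\Lambda R/L^{26}\le R/8$ of each $y$. These members have disjoint balls and are within $2R$ of $v$.
Hence a member of $\cB_{i+1}$ is within $22\Lambda R$ of $v$, and so within $25\Lambda r$ of $u$.

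Taking $r=\diam G$ and $i=2j^*$ proves \eqref{eq:goal}.
\end{proof}

\appendix
\section{Deadlock on the chain}\label{app}

Here $G=\Z$, the signals are regular, and the costs are as in Example~\ref{ex:cost}, with $0\le a\le b$. Let $z_u=z(W_u)$ and
$Z_u(t)=\log\frac{X_u(t)}{1-X_u(t)}$, and put $\kappa(c)=\log\frac{1+c}{1-c}$. An agent who last played $1$ and draws the cost $c$
switches if $Z_u(t)<-\kappa(c)$, and symmetrically for action $0$. Since $z$ is non-atomic, ties have probability zero, and we let
an indifferent agent keep her action.

\subsection{Messages}

Let $f$ and $g$ be sequences of actions. Consider the agents of a half-line. They use their strategies from $\Z$, but the agent at
the end is shown the fixed sequence $g$ in place of her missing neighbor. Let $p_s^t(f|g)$ be the probability, in state $s$, that
she follows $f$ through period $t$. Define the \emph{message}
\[
 m_t(f|g)=\log\frac{p_1^t(f|g)}{p_0^t(f|g)} .
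\]
The two probabilities vanish together, and in that case we set $m_t=0$.

By induction on time, two neighbors in $\Z$ follow $f$ and $g$ exactly when each half-line produces its own sequence upon being
shown the other (cf.~\cite{KT}). Hence if $u$ has followed $g$ and her neighbors have followed $f$ and $f'$, then
\begin{equation}\label{eq:cavity}
 Z_u(t+1)=z_u+m_t(f|g)+m_t(f'|g).
\end{equation}
We use this formula to define strategies after histories of probability zero as well. Writing a bar for the exchange of $0$ and
$1$, symmetry gives $m_t(\bar f|\bar g)=-m_t(f|g)$.

\begin{lemma}\label{lem:mono}
Suppose that $f(t)=f(t+1)=1$ and $p_0^t(f|g)>0$.
\begin{enumerate}
\item If $p_0^{t+1}(f|g)>0$, then $m_{t+1}(f|g)\ge m_t(f|g)$.
\item If $m_t(g|f)\ge0$, then $p_1^{t+1}(f|g)-p_0^{t+1}(f|g)\ge p_1^t(f|g)-p_0^t(f|g)$. Moreover $m_{t+1}(f'|g)\le0$, where $f'$
agrees with $f$ through $t$ and $f'(t+1)=0$.
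\end{enumerate}
\end{lemma}
\begin{proof}
On the event that the end agent has followed $f$ through $t$, let $\zeta$ be the log-likelihood ratio of her observations in the
half-line process. This is the sum of her own $z$ and the message from her real neighbor. By \eqref{eq:cavity}, she switches if
$\zeta+m_t(g|f)<-\kappa(c)$. Her probability of keeping action $1$ is thus non-decreasing in $\zeta$, and so it is non-negatively
correlated with $e^\zeta$ in state $0$. This is the first claim. If $m_t(g|f)\ge0$, then she switches only when $\zeta<0$. Switching
is then at least as likely in state $0$ as in state $1$, which is the second claim.
\end{proof}

\subsection{A block that stays wrong}

Let $\mathbf 1=(1,1,1,\dots)$ and $h=(0,1,1,\dots)$. The message carried by a first action of $1$ is
$\lambda=\log(\mu_1(z>0)/\mu_0(z>0))>0$.

An agent with $z<0$ can switch to $1$ in period $2$ only if both of her neighbors played $1$ in period $1$. She then switches if
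$z+2\lambda>\kappa(c)$. Hence $m_2(h|\mathbf1)$ and $m_2(h|\bar h)$ have a common value $\ell$. As $b\to0$, uniformly in $a$,
\[
 \ell\to\lambda+\log\frac{\mu_1(-2\lambda<z<0)}{\mu_0(-2\lambda<z<0)} .
\]
This limit is positive: the set $\{z<0\}$ has log-likelihood ratio $-\lambda$, and we have removed from it the set
$\{z\le-2\lambda\}$, which has positive probability and a smaller ratio. Choose $b_0>0$ so that
$\kappa(b)<\min\{\ell,\lambda/2\}$ whenever $0\le a\le b\le b_0$. From now on assume that $b\le b_0$.

By Lemma~\ref{lem:mono} and induction on $t$, the probabilities that define the following three messages are positive, the messages
are non-decreasing in $t$, and
\begin{equation}\label{eq:pos}
 m_t(\mathbf1|\mathbf1)\ge\lambda,\qquad m_t(\mathbf1|h)\ge\lambda,\qquad m_t(h|\mathbf1)\ge\ell\ \ (t\ge2).
\end{equation}
The same lemma shows that $p_1^t(\mathbf1|h)\ge p_1^2(\mathbf1|h)-p_0^2(\mathbf1|h)>0$ for all $t$.

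Let $r_t(z)$ be the probability that an agent with log-likelihood ratio $z$ follows $h$ through period $t$, when her neighbors follow
$\mathbf 1$ and $\bar h$. Let
\[
 \Theta_t=\log\frac{\E_1[r_t(z)]}{\E_0[r_t(z)]}=\log\frac{\E_0[e^zr_t(z)]}{\E_0[r_t(z)]}.
\]

\begin{lemma}\label{lem:trap}
For every $t\ge2$ we have $\E_0[r_t(z)]>0$. If $u$ has followed $h$ through period $t$, and her neighbors have followed $\mathbf1$ and
$\bar h$, then
\[
 Z_u(t+1)\ge z_u-\Theta_t .
\]
\end{lemma}
\begin{proof}
Consider a half-line whose end agent $u$ is shown $\bar h$, and let $w$ be her real neighbor. We prove the lemma by induction, together
with the following claim: almost surely, if $u$ follows $h$ through $t$, then $w$ follows $\mathbf1$ through $t-1$. For $t=2$, the claim
and the positivity of $\E_0[r_2(z)]$ were noted above.

Assume both up to time $t$. Then $p_s^t(h|\bar h)=p_s^{t-1}(\mathbf1|h)\,\E_s[r_t(z)]>0$, and so
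$m_t(h|\bar h)=m_{t-1}(\mathbf1|h)+\Theta_t$. If $w$ follows $\mathbf1$ through $t$, then \eqref{eq:cavity} gives
\[
 Z_u(t+1)=z_u+m_t(\mathbf1|h)-m_{t-1}(\mathbf1|h)-\Theta_t\ge z_u-\Theta_t .
\]
In particular $u$ keeps her action when $z_u\ge\Theta_t$. This set has positive mass under the weight $r_t$, so $\E_0[r_{t+1}(z)]>0$.

Suppose instead that $w$ first plays $0$ in period $t$. Her message is then at most $0$. For $t=2$ it equals $m_2(\bar h|h)=-\ell$, and
for $t\ge3$ this follows from Lemma~\ref{lem:mono} and \eqref{eq:pos}. Also $z_u<0$, and $m_t(h|\bar h)\ge\ell$ by Lemma~\ref{lem:mono}.
Hence $Z_u(t+1)<-\ell<-\kappa(b)$, and $u$ switches whatever her cost. This proves the claim for $t+1$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $Q_t=\{z:r_t(z)=1\}$. There is a $c>0$, which depends on the signals and the costs but not on $t$, such that
\[
 \P_0[A_0(1)=\dots=A_0(t)=1]\ge c\,\mu_0(Q_t)^2\mu_1(Q_t)^2 .
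\]
\end{lemma}
\begin{proof}
We exhibit an event on which agents $-3,\dots,4$ follow
\[
 \bar{\mathbf1},\ \ \bar h,\ \ h,\ \ \mathbf1,\ \ \mathbf1,\ \ h,\ \ \bar h,\ \ \bar{\mathbf1}
\]
through period $t$. Require that $z_0,z_1>0$, that $z_{-1},z_2,-z_{-2},-z_3\in Q_t$, and that the half-lines ending at $-3$ and at $4$
follow $\bar{\mathbf1}$ through $t$ when shown $\bar h$. By independence and symmetry, in state $0$ this has probability
\[
 \mu_0(z>0)^2\,\mu_0(Q_t)^2\,\mu_1(Q_t)^2\,p_1^t(\mathbf1|h)^2,
\]
and the last factor is bounded below.

Almost surely on this event, no agent is the first to depart from her sequence. For $-3$ and $4$ this is assumed. For $-2,-1,2$ and $3$ it
is the definition of $Q_t$, together with symmetry. For $u\in\{0,1\}$, \eqref{eq:cavity} and \eqref{eq:pos} give
$Z_u\ge z_u+\lambda-\lambda>0$ in every period after the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}, second part]
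Let $z^*\in[-\lambda,0]$ be the essential supremum of $z$ on $\{z<0\}$. Then $\Theta_t\le z^*$ for all $t$. Since $a>0$, the set
$Q=\{z<0:\ z>z^*-\kappa(a)\}$ has positive probability in both states. Consider an agent with $z\in Q$ whose neighbors follow $\mathbf1$ and
$\bar h$. She switches to $1$ in period $2$, because $z+2\lambda>\lambda-\kappa(a)>\kappa(b)$. She never switches again, because by
Lemma~\ref{lem:trap} her log-likelihood ratio stays above $-\kappa(a)$. Thus $Q\subseteq Q_t$ for all $t$, and we let $t\to\infty$ in
Lemma~\ref{lem:block}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Choose $1=F_0>F_1>\cdots$ with $F_j\to0$ and $F_{2t}^5\ge\eps_t$ for all large $t$. Let $w_j=F_j-F_{j+1}$, $d_0=1$ and
$d_{j+1}=w_jd_j/2$. Let $D$ be a random variable which, with probability $w_j$, is uniform on $[d_j/2,d_j]$. Let $X=(1\pm D)/2$ with an
independent fair sign, and let $\pi$ be the law of $X$. Take $\mu_1(dx)=2x\,\pi(dx)$ and $\mu_0(dx)=2(1-x)\,\pi(dx)$. These signals are
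regular, and the initial belief is $X$.

In the unperturbed model $a=b=0$. Up to a null set, $r_t$ is then the indicator of $Q_t=\{X<\half,\ D\le q_t\}$ for some $q_t>0$, and
$\Theta_t$ is the log-odds of the belief $\E[X\mid Q_t]$. By Lemma~\ref{lem:trap},
\[
 q_{t+1}\ge\E[D\mid D\le q_t].
\]
If $q_t\ge d_j$, then the right side is at least $w_jd_j/2=d_{j+1}$. Since $d_j\to0$, there is a $j_0$ with $q_t\ge d_{j_0+t}$ for all $t\ge2$.
For large $t$ it follows that $\mu_s(Q_t)\ge F_{2t}/4$ in both states. By Lemma~\ref{lem:block} and translation invariance,
$\P[A_u(t)\ne S]\ge c'F_{2t}^4$ for some $c'>0$, and this is at least $\eps_t$ for all large $t$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Aaronson} S.~Aaronson. The complexity of agreement. \emph{Proceedings of STOC}, 2005.
\bibitem{Aumann} R.~Aumann. Agreeing to disagree. \emph{Annals of Statistics} 4, 1976.
\bibitem{Banerjee} A.~Banerjee. A simple model of herd behavior. \emph{Quarterly Journal of Economics} 107, 1992.
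\bibitem{BHW} S.~Bikhchandani, D.~Hirshleifer and I.~Welch. A theory of fads, fashion, custom, and cultural change as informational cascades. \emph{Journal of Political Economy} 100, 1992.
\bibitem{GK} D.~Gale and S.~Kariv. Bayesian learning in social networks. \emph{Games and Economic Behavior} 45, 2003.
\bibitem{GP} J.~Geanakoplos and H.~Polemarchakis. We can't disagree forever. \emph{Journal of Economic Theory} 28, 1982.
\bibitem{GPR} J.~Goeree, T.~Palfrey and B.~Rogers. Social learning with private and common values. \emph{Economic Theory} 28, 2006.
\bibitem{HMST} M.~Harel, E.~Mossel, P.~Strack and O.~Tamuz. Rational groupthink. \emph{Quarterly Journal of Economics} 136, 2021.
\bibitem{HST} W.~Huang, P.~Strack and O.~Tamuz. Learning in repeated interactions on networks. \emph{Econometrica} 92, 2024.
\bibitem{KM} Y.~Kanoria and A.~Montanari. Majority dynamics on trees and the dynamic cavity method. \emph{Annals of Applied Probability} 21, 2011.
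\bibitem{KT} Y.~Kanoria and O.~Tamuz. Efficient Bayesian social learning on trees. arXiv:1102.1398.
\bibitem{LS} I.~Lobel and E.~Sadler. Preferences, homophily, and social learning. \emph{Operations Research} 64, 2016.
\bibitem{SLE} E.~Mossel, M.~Mueller-Frank, A.~Sly and O.~Tamuz. Social learning equilibria. \emph{Econometrica} 88, 2020.
\bibitem{MST11} E.~Mossel, A.~Sly and O.~Tamuz. From agreement to asymptotic learning. arXiv:1105.4765.
\bibitem{MST} E.~Mossel, A.~Sly and O.~Tamuz. Asymptotic learning on Bayesian social networks. \emph{Probability Theory and Related Fields} 158, 2014.
\bibitem{MST15} E.~Mossel, A.~Sly and O.~Tamuz. Strategic learning and the topology of social networks. \emph{Econometrica} 83, 2015.
\bibitem{RSV} D.~Rosenberg, E.~Solan and N.~Vieille. Informational externalities and emergence of consensus. \emph{Games and Economic Behavior} 66, 2009.
\bibitem{RV} D.~Rosenberg and N.~Vieille. On the efficiency of social learning. \emph{Econometrica} 87, 2019.
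\bibitem{Rospuskova} O.~Rospuskova. Learning faster by watching others. arXiv:2612.04712.
\bibitem{SS} L.~Smith and P.~S{\o}rensen. Pathological outcomes of observational learning. \emph{Econometrica} 68, 2000.
\end{thebibliography}
\end{document}
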